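\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\nn}{\mathcal{N}}
\newcommand{\pdist}{\mathrm{pdist}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{R})}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}

\begin{document}

\title[Measured walls and braid groups]{Measured walls for quasi-projective groups and the cubulation of braid groups}
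\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that braid groups on at least four strands cannot act properly, or freely, on a finite dimensional CAT(0) cube complex, nor on a complete median space of finite rank. In particular, they are not virtually special. The same holds for every mapping class group that is not virtually free. The result follows from a description of the actions of fundamental groups of smooth quasi-projective varieties on median spaces of finite rank, obtained by attaching a holomorphic foliation to each measured wall.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

\textbf{1.a. Braid groups and median spaces.}\quad A metric space is \emph{median} if, for any three points, exactly one point lies between each two of them. Its \emph{rank} is the largest number of pairwise transverse convex walls. The vertex set of a CAT(0) cube complex of dimension $r$ is a complete median space of rank $r$, and real trees are median spaces of rank one.

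Whether the braid group $B_n$ can act properly on a CAT(0) cube complex is a question that goes back to Charney and Wise \cite{Charney,Wise}; see the discussion in \cite{Haettel}. So does the related question of whether $B_n$ is \emph{virtually special}, that is, has a finite index subgroup that embeds in a right-angled Artin group. Both answers are positive for $n\leq 3$. For $n\geq 4$, Huang, Jankiewicz and Przytycki \cite{HJP} and Haettel \cite{Haettel} excluded actions that are both proper and \emph{cocompact}, even for finite index subgroups. Their arguments concern convex hulls of flats, and depend on cocompactness.

For mapping class groups in genus at least three, Dehn twists obstruct all proper semisimple actions on CAT(0) spaces \cite{KL,Bridson}. There is no such obstruction for $B_4$, which is a CAT(0) group \cite{Brady}. Nor is there an obstruction in coarse geometry, since mapping class groups are quasi-isometric to finite dimensional CAT(0) cube complexes \cite{Petyt}. We prove the following.

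\begin{thm}\label{thm:main}
Let $\Gamma$ be a finite index subgroup of $B_n$, with $n\geq 4$. In every isometric action of $\Gamma$ on a complete median space of finite rank, the stabilizer of some point contains a non-abelian free group.
\end{thm}

\begin{cor}\label{cor:special}
For $n\geq 4$, no finite index subgroup of $B_n$ acts properly or freely on a finite dimensional CAT(0) cube complex, and none embeds in a right-angled Artin group or in a Coxeter group. In particular, $B_n$ is virtually special if and only if $n\leq 3$.
\end{cor}

The obstruction lies in the pure mapping class group of the sphere with five punctures, so it applies to every group containing this one.

\begin{cor}\label{cor:mcg}
The conclusion of Theorem \ref{thm:main} holds for $\mathrm{Aut}(F_2)$, and for the mapping class group $\Mod(S_{g,n})$ of the orientable surface of genus $g$ with $n$ punctures when $3g-3+n\geq 2$. Thus $\Mod(S_{g,n})$ acts properly on a median space of finite rank if and only if it is virtually free.
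\end{cor}

\medskip

\textbf{1.b. Quasi-projective groups.}\quad A group is \emph{quasi-projective} if it is the fundamental group of a smooth connected complex quasi-projective variety. The results above are consequences of the next one.

\begin{thm}\label{thm:qp}
Let $G$ be a quasi-projective group acting by isometries on a complete median space $X$ of finite rank $r$. There are a finite index subgroup $G_0$ and homomorphisms $\rho_1,\dots,\rho_s:G_0\to\PSL$, with $0\leq s\leq r$, such that $N=\bigcap_i\ker\rho_i$ has the following properties.
\begin{enumerate}
\item Every finitely generated subgroup of $N$ has a finite orbit in the Roller compactification of $X$.
\item If $N$ contains a non-abelian free group, then so does the stabilizer of some point of $X$.
\end{enumerate}
\end{thm}

The closest earlier work concerns \emph{compact} K\"ahler manifolds. Delzant and Py \cite{DP} studied the actions of their fundamental groups on finite dimensional CAT(0) cube complexes, following Delzant and Gromov \cite{DG}, and Py \cite{Py} studied their homomorphisms to Coxeter groups. We borrow from \cite{DG,DP} the plan of attaching a pluriharmonic function to a wall and of comparing the functions of two disjoint walls. The two integrations by parts that we use are versions of the Siu--Sampson formula and of Gromov's cup product argument \cite{Gromov}; see also \cite{ABCKT,NR}.

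In the non-compact case a new difficulty appears. In a proper action, a loop of infinite order around a divisor at infinity has unbounded orbits, and equivariant maps of finite energy need not exist. Harmonic maps of infinite energy have been constructed for other targets, for instance in \cite{JZ}. We do not rely on those constructions.

\medskip

\textbf{1.c. The role of measured walls.}\quad Our approach to median spaces has parallels with that of Chatterji and Dru\c{t}u \cite{CD}. They enlarge a space with measured walls by adding its admissible sections, which are consistent choices of one side for each wall. They keep the new points under control by confining the relevant walls to a bounded ball, where a local finiteness condition bounds their measure. They also point out that complex geometry can be incompatible with walls.

We enlarge the space to \emph{fractional sections}, which share a unit weight between the two sides of each wall. These form a convex subset of an affine Hilbert space, so they can be the values of a harmonic map. We control them by a similar kind of local finiteness (Lemma \ref{lem:locfin}), and this is what makes the cup product argument work at infinity. Moreover, the wall metric is proportional to the \emph{square} of the Hilbert distance. As a result, the energy diverges only linearly with the distance, which is slow enough.

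\medskip

\textbf{1.d. What remains open.}\quad Finite rank is essential to our argument. We settle the question of virtual specialness completely, but the question on proper actions only in finite dimension.

\begin{quest}
Does $B_4$ act metrically properly on an infinite dimensional CAT(0) cube complex, or on a median space of infinite rank?
\end{quest}

By \cite{CDH}, the second part asks whether $B_4$ has the Haagerup property. The lattices considered in \cite{CD} show that infinite rank can change the answer to such questions.

\medskip

\textbf{1.e. Plan of the paper.}\quad Section \ref{sec:walls} contains the local finiteness estimates, and uses them to split off the walls responsible for almost invariant vectors. In Section \ref{sec:harmonic} we construct a pluriharmonic map. Section \ref{sec:foliations} compares the foliations of different walls and proves Theorem \ref{thm:qp}. Section \ref{sec:braids} treats braid groups and mapping class groups.

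\section{Spaces with measured walls of finite rank.}\label{sec:walls}

We only need walls on a countable set, and this avoids all measurability issues.

\begin{defn}\label{def:walls}
Let $Y$ be a countable set and let $\hh\subseteq\{0,1\}^Y$ be the Borel set of its non-empty proper subsets, called \emph{half-spaces}. For $x\in Y$ put $\sigma_x=\{h\in\hh\mid x\in h\}$. A \emph{structure of measured walls} on $Y$ is a Borel measure $\mu$ on $\hh$, invariant under $h\mapsto h^c$, such that
$$\pdist(x,y):=\mu(\sigma_y\setminus\sigma_x)<\infty\quad\hbox{for all }x,y\in Y.$$
Two half-spaces $h,k$ are \emph{nested} if one contains the other. They are \emph{transverse} if each of $h,h^c$ meets each of $k,k^c$. The structure has \emph{rank at most $r$} if the $(r+1)$-tuples of pairwise transverse half-spaces form a $\mu^{r+1}$-null set.
\end{defn}

Such a measure is $\sigma$-finite, and rank at most $0$ means that $\mu=0$. The restriction of $\mu$ to a Borel set that is \emph{symmetric}, that is, invariant under $h\mapsto h^c$, is again a structure of measured walls.

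\begin{exmp}\label{ex:median}
Let $X$ be a complete median space of rank $r$. Its set $\hh(X)$ of convex half-spaces carries a measure, invariant under isometries and under complementation, for which the half-spaces containing $y$ and not $x$ have measure $\mathrm{dist}(x,y)$; see \cite{CDH,F2}. Let $Y$ be an orbit of a countable group $G$ of isometries. Restrict the measure to the half-spaces that cut $Y$, and push it forward by $h\mapsto h\cap Y$. This gives a $G$-invariant structure of measured walls on $Y$, of rank at most $r$.
\end{exmp}

\begin{defn}
Let $\A(\mu)$ be the affine Hilbert space of classes of functions $f:\hh\to\R$ such that $f-1_{\sigma_x}\in L^2(\mu)$ for some, hence every, $x\in Y$. The closed convex hull $\kk(\mu)$ of the points $1_{\sigma_x}$ is the set of \emph{fractional sections}.
\end{defn}

Note that $\|1_{\sigma_x}-1_{\sigma_y}\|^2=2\,\pdist(x,y)$. Every $f\in\kk(\mu)$ satisfies $0\leq f\leq 1$ and $f(h^c)=1-f(h)$ almost everywhere. A group $G$ acting on $Y$ and preserving $\mu$ acts isometrically on $\A(\mu)$ by $(gf)(h)=f(g^{-1}h)$, and preserves $\kk(\mu)$. We say that it \emph{almost fixes points} if, for each finite $E\subseteq G$ and each $\varepsilon>0$, some point is moved less than $\varepsilon$ by all the elements of $E$.

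\begin{notation}
For a half-space $h$ and a non-empty set $Z\subseteq Y$, put
$$\sep(Z,h)=\mu\{l\in\hh\mid h\subseteq l,\ l\cap Z=\emptyset\}.$$
This is at most $\pdist(z,y)$ for all $z\in Z$ and $y\in h$. Writing $\sep(x,h)$ for $\sep(\{x\},h)$, we have $|\sep(x,h)-\sep(y,h)|\leq\pdist(x,y)$. For $k\in\hh$ and $R>0$, put
$$\nn_R(k)=\{h\in\hh\mid h\cap k=\emptyset,\ \sep(k,h)\leq R\}.$$
\end{notation}

All our bounds on measures of sets of walls come from one counting argument.

\begin{lem}\label{lem:count}
Let $B\subseteq\hh$ be a Borel set and let $q\geq 2$. Assume that almost every $q$-tuple in $B$ has two nested terms, and that $\mu\{l\in B\mid h\subseteq l\}\leq R$ for every $h\in B$. Then $\mu(B)\leq q(q-1)R$.
\end{lem}

\begin{proof}
Let $B'\subseteq B$ have finite measure $a$. For $i\neq j$, the $q$-tuples in $B'$ with $h_i\subseteq h_j$ have measure at most $aR\,a^{q-2}$. Hence $a^q\leq q(q-1)Ra^{q-1}$, and we conclude by $\sigma$-finiteness.
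\end{proof}

\begin{lem}\label{lem:locfin}
Assume that $\mu$ has rank at most $r$. For all $f\in\kk(\mu)$, $k\in\hh$ and $R>0$,
$$\int_{\nn_R(k)}f\,d\mu\leq r(r+1)R.$$
\end{lem}

\begin{proof}
We may assume that $r\geq 1$. By Fatou's lemma, the inequality defines a closed convex subset of the set of non-negative functions in $\A(\mu)$. So it is enough to bound the measure of $B=\sigma_x\cap\nn_R(k)$.

Two elements of $B$ both contain $x$ and both miss $k$, so they are nested or transverse. Hence almost every $(r+1)$-tuple in $B$ has two nested terms. For $h\in B$, the elements of $B$ that contain $h$ have measure at most $\sep(k,h)\leq R$. Lemma \ref{lem:count} applies.
\end{proof}

\begin{rem}
The set $\nn_R(k)$ may well have infinite measure. The lemma says that a fractional section only sees a bounded part of it. This is analogous to the $\mu$-local finiteness of \cite{CD}.
\end{rem}

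To solve the Laplace equation we will need a spectral gap. The next result isolates the walls for which it fails. The use of almost invariant measures on half-spaces is inspired by \cite{CFI}.

\begin{prop}\label{prop:split}
Let a countable group $G$ preserve a structure of measured walls $\mu$ of finite rank. There is a partition $\hh=\hh'\sqcup\hh''$ into symmetric $G$-invariant Borel sets such that $L^2(\mu|_{\hh'})$ has no almost invariant vectors and $G$ almost fixes points in $\A(\mu|_{\hh''})$.
\end{prop}

\begin{proof}
We use induction on a bound $r$ for the rank. If $L^2(\mu)$ has no almost invariant vectors, which includes the case $r=0$, take $\hh'=\hh$.

Otherwise, squaring and symmetrizing almost invariant unit vectors gives probability measures $\nu_n\ll\mu$, invariant under complementation, with $\|g\nu_n-\nu_n\|\to0$ for all $g\in G$. Put
$$u_n(h)=\nu_n\{k\mid k\subseteq h\}.$$
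Apply weak compactness and Mazur's lemma in the $L^2$ space of a probability measure equivalent to $\mu$. After replacing the $\nu_n$ by convex combinations of later terms, we may assume that $u_n$ converges almost everywhere. The function $u=\limsup u_n$ is $G$-invariant. For almost every tuple of pairwise disjoint half-spaces,
\begin{equation}\label{eq:disjoint}
\sum_i u(h_i)\leq 1.
\end{equation}

Let $\hh_0=\{h\mid u(h)=u(h^c)=0\}$. The half-spaces that are not transverse to $h$ have $\nu_n$-measure at most $2u_n(h)+2u_n(h^c)$. For almost every pairwise transverse tuple $(h_1,\dots,h_r)$, almost no half-space is transverse to all the $h_i$. Therefore $\sum_i(u(h_i)+u(h_i^c))\geq 1/2$ for almost every such tuple. This shows that $\mu|_{\hh_0}$ has rank at most $r-1$, so the induction hypothesis applies to it. It remains to prove that $G$ almost fixes points in $\A(\mu|_{\hh\setminus\hh_0})$.

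Fix $\eta>0$ and let $\hh_\eta=\{h\mid\max(u(h),u(h^c))>\eta\}$. For $x\in Y$ and $R>0$ consider
$$B_R(x)=\{h\mid x\notin h,\ \sep(x,h)\leq R,\ u(h)>\eta\}.$$
Two elements of this set are disjoint, transverse or nested. By \eqref{eq:disjoint}, the bound on the rank and Ramsey's theorem, there is $q=q(r,\eta)$ such that almost every $q$-tuple in $B_R(x)$ has two nested terms. Lemma \ref{lem:count} gives $\mu(B_R(x))\leq q^2R$.

Define $t:\hh_\eta\to\{0,\frac12,1\}$ by $t(h)=0$ if $u(h)\leq\eta$, by $t(h)=1$ if $u(h^c)\leq\eta$, and by $t(h)=\frac12$ otherwise. Then $t(h)+t(h^c)=1$. For $h\in\hh_\eta$ with $x\notin h$, put
$$f_x(h)=t(h)\max\Big(0,\,1-\frac{\sep(x,h)}{R}\Big),\qquad f_x(h^c)=1-f_x(h).$$
On the rest of $\hh\setminus\hh_0$ put $f_x=1_{\sigma_x}$. The function $f_x$ differs from $1_{\sigma_x}$ only on $B_R(x)$ and on the complements of its elements. So $f_x\in\A(\mu|_{\hh\setminus\hh_0})$, and $gf_x=f_{gx}$.

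Let $D=\pdist(x,y)$. On $\hh_\eta$ we have $|f_x-f_y|\leq D/R$. If $h$ does not separate $x$ from $y$, this follows from the Lipschitz property of $\sep$. If $y\in h$ and $x\notin h$, it holds because
$$0\leq t(h)-f_x(h)\leq t(h)D/R\quad\hbox{and}\quad 0\leq f_y(h)-t(h)\leq t(h^c)D/R.$$
Consequently
$$\|f_x-f_y\|^2\leq\frac{D^2}{R^2}(4q^2R+2D)+\mu\big((\sigma_x\vartriangle\sigma_y)\setminus(\hh_0\cup\hh_\eta)\big).$$
Take $y=gx$, with $g$ in a given finite set. The last term is small when $\eta$ is small, and the other term is then small when $R$ is large.
\end{proof}

\section{Harmonic maps with slowly growing energy.}\label{sec:harmonic}

Let $M$ be a smooth connected quasi-projective variety of dimension $m\geq1$. Let $T$ be its universal cover, and let $G=\pi_1(M)$, with a word length $|\cdot|$. We view $G$-invariant functions and forms on $T$ as living on $M$. The letter $C$ denotes constants that may change from line to line.

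Choose a smooth projective compactification $\overline M$ whose boundary is a divisor with simple normal crossings. Cover it by finitely many polydisc charts $U$, each relatively compact in a larger chart, in which the boundary is given by $z_1\cdots z_b=0$ for some $b=b(U)\geq0$. For $i\leq b$ write $z_i=e^{2\pi\sqrt{-1}\tau_i}$, with $\tau_i=x_i+\sqrt{-1}\,y_i$. We normalize the charts so that $U\cap M$ is given by $y_i>1$ for $i\leq b$ and $|z_i|<1$ for $i>b$.

The variety $M$ carries a complete K\"ahler metric of Poincar\'e type \cite{CG}, with K\"ahler form $\kappa$. On each $U\cap M$ it is bi-Lipschitz to
$$\sum_{i\leq b}\frac{dx_i^2+dy_i^2}{y_i^2}+\sum_{i>b}|dz_i|^2.$$
Let $(\theta_U)$ be a smooth partition of unity on $\overline M$ subordinate to the charts. Each $|d\theta_U|$ is bounded in this metric. Put
$$\ell=\sum_U\theta_U\Big(1+\sum_{i\leq b(U)}y_i\Big).$$
The function $\ell:M\to[1,\infty)$ is proper. On each chart it is comparable to $1+\sum y_i$, because two local equations of the boundary differ by a unit. It follows that
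\begin{equation}\label{eq:ell}
|d\ell|\leq C\ell,\qquad\int_M\ell^{1-2\delta}\leq \frac C\delta\quad\hbox{for }0<\delta\leq\tfrac12.
\end{equation}

Throughout this section, $G$ acts by isometries on a separable real affine Hilbert space $\A$ with direction $V$, and preserves a closed convex subset $\kk$. We make two assumptions:
\begin{enumerate}
\item[(H1)] there is $a\in\kk$ such that $\|ga-a\|^2\leq C|g|$ for all $g\in G$;
\item[(H2)] the representation on $V$ has no almost invariant vectors.
\end{enumerate}

\begin{lem}\label{lem:initial}
There is a smooth equivariant map $F_0:T\to\kk$ with $|dF_0|^2\leq C\ell$.
\end{lem}

\begin{proof}
Let $\psi\geq0$ be a smooth function on $\R$, positive on $[-1,1]$ and supported in $[-2,2]$. For $n\in\Z$ and $\tau=x+\sqrt{-1}\,y$ with $y>1$, put
$$c(n,\tau)=\frac{\psi((x-n)/y)}{\sum_{j\in\Z}\psi((x-j)/y)}.$$
The denominator is comparable to $y$, so $\sum_n|dc(n,\cdot)|\leq C$ in the hyperbolic metric.

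For each chart $U$, fix a component $\widetilde U$ of the preimage of $U\cap M$ in $T$. Its stabilizer is generated by commuting elements $\gamma_1,\dots,\gamma_b$, which correspond to the translations $\tau_i\mapsto\tau_i+1$. The formula
$$F_U(\tau,z)=\sum_{n\in\Z^b}\Big(\prod_{i\leq b}c(n_i,\tau_i)\Big)\,\gamma_1^{n_1}\cdots\gamma_b^{n_b}a$$
is $\Z^b$-equivariant. It therefore defines a map $\widetilde U\to\kk$, which we extend equivariantly to the whole preimage of $U\cap M$. Set $F_0=\sum_U\theta_UF_U$.

Near a point $p$, the map $F_0$ is a convex combination $\sum_jc_j\,g_ja$ with $\sum_j|dc_j|\leq C$. We claim that the elements $g_j$ that contribute at $p$ are at word distance at most $C\ell(p)$ from one another. The real oriented blow-up of $\overline M$ along the boundary is a compact manifold with corners, with interior $M$. Lift a Riemannian metric on it to $T$. For this auxiliary metric, an orbit map $g\mapsto gp_0$ is a quasi-isometry, and the parts of $\widetilde U$ defined by $|x_i|\leq 1$ are bounded. Only the terms with $|x_i-n_i|\leq2y_i$ contribute to $F_U$. So $p$ is within $C\ell(p)$ of each $g_jp_0$, which proves the claim.

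By (H1), the points $g_ja$ are within $C\sqrt{\ell(p)}$ of one another. Since $\sum_jdc_j=0$, the estimate follows.
\end{proof}

\begin{lem}\label{lem:poincare}
Every equivariant $W^{1,2}_{\mathrm{loc}}$ map $v:T\to V$ whose support is compact modulo $G$ satisfies
$$\int_M|v|^2\leq C\int_M|dv|^2.$$
\end{lem}

\begin{proof}
Hardy's inequality gives
$$\int_1^\infty\varphi^2\,\frac{dy}{y^2}\leq C\int_1^\infty(y\varphi')^2\,\frac{dy}{y^2}+C\int_1^2\varphi^2\,dy.$$
Apply it to $|v|$ in each chart, in the variables $y_1,\dots,y_b$ successively. We get
$$\int_M|v|^2\leq C\int_M|dv|^2+C\int_{M_0}|v|^2$$
for a fixed compact set $M_0\subseteq M$.

Let $B\subseteq T$ be a compact set of positive volume whose image contains $M_0$, and let $E$ be a finite generating set of $G$. Let $\Omega\subseteq T$ be a relatively compact smooth domain containing $B$ and $gB$ for all $g\in E$. If $\bar v$ is the mean of $v$ on $\Omega$, the Poincar\'e inequality gives $\int_\Omega|v-\bar v|^2\leq C\int_M|dv|^2$.

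For $g\in E$ and $p\in B$ we have $|g\bar v-\bar v|\leq|\bar v-v(p)|+|v(gp)-\bar v|$. Integrating over $B$ gives $|g\bar v-\bar v|^2\leq C\int_M|dv|^2$. By (H2), $|\bar v|^2$ satisfies a bound of the same form, and hence so does $\int_{M_0}|v|^2$.
\end{proof}

\begin{prop}\label{prop:harmonic}
There is an equivariant pluriharmonic map $F:T\to\kk$. Moreover, there are compactly supported Lipschitz functions $\chi_t:M\to[0,1]$, increasing to $1$ as $t\to\infty$, such that
\begin{equation}\label{eq:cutoff}
\lim_{t\to\infty}\int_M|d\chi_t|^2|dF|^2=0.
\end{equation}
\end{prop}

\begin{proof}
Exhaust $M$ by relatively compact smooth domains $\Omega_j$. If $M$ is compact, take $\Omega_j=M$. Consider the equivariant maps $F_0+v$ with $v$ of class $W^{1,2}_0$ over $\Omega_j$. By Lemma \ref{lem:poincare}, exactly one of them, $F_j=F_0+v_j$, minimizes the energy over $\Omega_j$. The nearest point projection onto $\kk$ is equivariant, is $1$-Lipschitz, and does not change $F_0$. By uniqueness, $F_j$ takes its values in $\kk$.

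Let $w=\ell^{-\delta}$, so that $|dw|\leq C\delta w$. Write $v=v_j$, extended by zero, and let $\|\cdot\|$ denote $L^2$ norms on $M$. Since $\int\langle dF_j,d(w^2v)\rangle=0$, we have
$$\|d(wv)\|^2=\int\langle dv,d(w^2v)\rangle+\int|dw|^2|v|^2=-\int\langle dF_0,d(w^2v)\rangle+\int|dw|^2|v|^2.$$
Lemma \ref{lem:poincare} gives $\|wv\|\leq C\|d(wv)\|$. Therefore
$$\|d(wv)\|^2\leq C\|w\,dF_0\|\,\|d(wv)\|+C\delta^2\|d(wv)\|^2.$$
For $\delta$ less than some $\delta_0$ independent of $j$, the last term can be absorbed. Using Lemma \ref{lem:initial} and \eqref{eq:ell}, we obtain
$$\int_M\ell^{-2\delta}\big(|v_j|^2+|dF_j|^2\big)\leq \frac C\delta\qquad\hbox{for }0<\delta<\delta_0.$$

A subsequence of $(F_j)$ thus converges weakly in $W^{1,2}_{\mathrm{loc}}$ to an equivariant map $F$ that satisfies the same bound. This map is harmonic, hence smooth. It takes its values in $\kk$, because $\kk$ is closed and convex. Choosing $\delta=1/t$ gives, for large $t$,
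$$\int_{\{\ell\leq e^{2t}\}}|dF|^2\leq Ct.$$
The function $\chi_t=\min(1,\max(0,2-t^{-1}\log\ell))$ is supported in $\{\ell\leq e^{2t}\}$ and satisfies $|d\chi_t|\leq C/t$. This proves \eqref{eq:cutoff}.

If $m=1$, then $F$ is pluriharmonic. If $m\geq2$, let $\beta=dd^cF$. This is a closed real $(1,1)$-form, and it is primitive because $F$ is harmonic. So $\langle\beta\wedge\beta\rangle\wedge\kappa^{m-2}$ is a negative constant times $|\beta|^2\kappa^m$. It is also the differential of the $G$-invariant form $\langle d^cF\wedge\beta\rangle\wedge\kappa^{m-2}$. Stokes' theorem gives
$$\int_M\chi_t^2|\beta|^2\leq C\int_M\chi_t|d\chi_t|\,|dF|\,|\beta|,\qquad\hbox{hence}\qquad\int_M\chi_t^2|\beta|^2\leq C\int_M|d\chi_t|^2|dF|^2.$$
By \eqref{eq:cutoff}, $\beta=0$.
\end{proof}

\section{Walls and foliations.}\label{sec:foliations}

We keep the notation $M,T,G$. Assume for now that $G$ preserves a structure of measured walls $\mu$ of rank at most $r$ on a countable set, and that $L^2(\mu)$ has no almost invariant vectors. Assumption (H1) holds for $a=1_{\sigma_x}$, by the triangle inequality for $\pdist$. Let $F:T\to\kk(\mu)$ be the map given by Proposition \ref{prop:harmonic}.

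The form $\omega=\partial F$ is closed and holomorphic, with values in $L^2(\mu;\C)$. Expanding in power series on countably many polydiscs, we can represent it by a measurable family of holomorphic $1$-forms $\omega_h$ on $T$. For almost every $h$,
$$\omega_{h^c}=-\omega_h,\qquad g^*\omega_h=\omega_{g^{-1}h}\quad(g\in G).$$
When $\omega_h\neq0$, it defines a singular holomorphic foliation of $T$. The next lemma shows that walls that do not cross define the same foliation.

\begin{lem}\label{lem:cup}
For almost every pair $(h,k)$ that is not transverse, $\omega_h\wedge\omega_k=0$.
\end{lem}

\begin{proof}
We may assume that $m\geq2$. Taking complements, it suffices to consider disjoint pairs. These form the union, over the integers $R\geq 1$, of the $G$-invariant sets
$$O_R=\{(h,k)\mid h\in\nn_R(k)\}.$$
Fix $R$ and let $W=L^2(O_R,\mu\times\mu)$. For $f\in\kk(\mu)$ and $\varphi\in L^2(\mu)$, Lemma \ref{lem:locfin} and the inequality $f^2\leq f$ give
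\begin{equation}\label{eq:tensor}
\int_{O_R}f(h)^2\varphi(k)^2\,d\mu(h)\,d\mu(k)\leq r(r+1)R\,\|\varphi\|^2.
\end{equation}
So $\vartheta=(F\otimes dF)|_{O_R}$ is an equivariant $W$-valued $1$-form, with $|\vartheta|\leq C|dF|$. To see that it is smooth, write
$$F\otimes dF=F(p_0)\otimes dF+(F-F(p_0))\otimes dF$$
and apply \eqref{eq:tensor} to the first term. The same formula shows that $d\vartheta$ is the restriction to $O_R$ of $dF\wedge dF$, where coefficients are multiplied by the tensor product.

The $(2,0)$-part of $d\vartheta$ is the closed form $\zeta=(\omega_h\wedge\omega_k)_{(h,k)\in O_R}$. For reasons of type,
$$d\big(\langle\vartheta\wedge\bar\zeta\rangle\wedge\kappa^{m-2}\big)=\langle\zeta\wedge\bar\zeta\rangle\wedge\kappa^{m-2},$$
where the bracket is the complex bilinear extension of the scalar product of $W$. The right-hand side is a positive constant times $|\zeta|^2\kappa^m$. Stokes' theorem and the Cauchy--Schwarz inequality now give
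$$\int_M\chi_t^2|\zeta|^2\leq C\int_M|d\chi_t|^2|\vartheta|^2\leq C\int_M|d\chi_t|^2|dF|^2.$$
By \eqref{eq:cutoff}, $\zeta=0$. Evaluating at a countable dense subset of $T$ proves the lemma.
\end{proof}

Let $\hh^*=\{h\mid\omega_h\neq0\}$. For $h,k\in\hh^*$ write $h\sim k$ if $\omega_h\wedge\omega_k=0$. This is an equivalence relation, since a non-zero holomorphic form on $T$ vanishes on a nowhere dense set.

\begin{lem}\label{lem:classes}
Up to a null set, $\hh^*$ is the union of $s\leq r$ equivalence classes $\hh_1,\dots,\hh_s$ of positive measure. The group $G$ permutes them, up to null sets.
\end{lem}

\begin{proof}
Assume that $\mu(\hh^*)>0$. By Lemma \ref{lem:cup} and the bound on the rank, almost every $(r+1)$-tuple in $\hh^*$ has two equivalent terms. Let $q\leq r$ be the largest integer such that the pairwise inequivalent $q$-tuples have positive measure. By Fubini's theorem, there is such a $q$-tuple for which almost every element of $\hh^*$ is equivalent to one of its terms. The last assertion follows from the equivariance of $\omega$.
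\end{proof}

Each class will give a homomorphism to $\PSL$, through the following version of Stein factorization.

\begin{lem}\label{lem:curve}
Let a group $\Gamma$ act holomorphically on a connected, simply connected complex manifold $T$, and by complex affine isometries on a Hilbert space $V$. Let $\Psi:T\to V$ be an equivariant holomorphic map whose differential has rank at most one everywhere. Assume that $\mathrm{Re}(\lambda\circ\Psi)$ is bounded and non-constant for some continuous linear form $\lambda$. Then there is a homomorphism $\rho:\Gamma\to\PSL$ such that $\Psi\circ g=\Psi$ for all $g\in\ker\rho$.
\end{lem}

\begin{proof}
Call \emph{branch} a germ of an injective holomorphic map $(\C,0)\to V$, up to holomorphic change of parameter.

Suppose that two such germs satisfy $\varphi_1(t_n)=\varphi_2(t_n')$ for sequences $t_n,t_n'\to0$ with $t_n\neq0$. The analytic set $\{\varphi_1(t)=\varphi_2(t')\}$ then contains a curve through the origin. Both coordinates are injective on this curve, so they are local parameters on its normalization. Hence $\varphi_1$ and $\varphi_2$ define the same branch. It follows that the set of all branches, with the injective holomorphic discs in $V$ as charts, is a Hausdorff complex manifold of dimension one. The group $\Gamma$ acts on it.

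The level sets of $\Psi$ define a $\Gamma$-invariant singular foliation of codimension one. Locally it is given by the form $d(\lambda\circ\Psi)$ divided by the greatest common divisor of its coefficients. Its singular set has complex codimension at least two. The complement $T^\circ$ is therefore connected and simply connected. Near $p\in T^\circ$ we can write $\Psi=\psi\circ z$, where $z$ is a holomorphic submersion to a disc with $z(p)=0$.

Choose $z$ so that $\lambda\psi(z)=\lambda\psi(0)+z^j$ for some $j\geq1$. The $j$-th roots of unity $\xi$ such that $\psi(\xi z)\equiv\psi(z)$ form a group, of order $e$ say. For any other $j$-th root of unity, $\psi(\xi z)-\psi(z)$ has an isolated zero at $0$. So $\psi(z)=\varphi(z^e)$, with $\varphi$ injective near $0$. By the second paragraph, the branch of $\varphi$ depends only on $p$. We denote it by $f(p)$.

The map $f$ is holomorphic, open and equivariant. Its image $\Sigma$ is a connected Riemann surface through which $\Psi|_{T^\circ}$ factors. Thus $\Sigma$ carries a bounded non-constant harmonic function, and its universal cover is the hyperbolic plane. Let $\tilde f$ be a lift of $f$ to this cover. For $g\in\Gamma$, exactly one lift $\rho(g)\in\PSL$ of the action of $g$ on $\Sigma$ satisfies $\tilde f\circ g=\rho(g)\circ\tilde f$. By uniqueness, $\rho$ is a homomorphism. If $\rho(g)=1$, then $f\circ g=f$, and so $\Psi\circ g=\Psi$.
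\end{proof}

We now drop the assumption on almost invariant vectors and combine the preceding results.

\begin{thm}\label{thm:walls}
Let a quasi-projective group $G$ preserve a structure of measured walls $\mu$ of rank at most $r$ on a countable set. There are a finite index subgroup $G_0$ and homomorphisms $\rho_1,\dots,\rho_s:G_0\to\PSL$, with $s\leq r$, such that $N=\bigcap_i\ker\rho_i$ almost fixes points in $\A(\mu)$.
\end{thm}

\begin{proof}
Let $\hh=\hh'\sqcup\hh''$ be the partition of Proposition \ref{prop:split}. Then $\A(\mu)$ is the product of $\A(\mu|_{\hh'})$ and $\A(\mu|_{\hh''})$, and $G$ almost fixes points in the second factor. It suffices to arrange that $N$ fixes a point in the first. We may therefore assume that $\hh=\hh'$, and use the map $F$ above.

Let $G_0$ be the finite index subgroup that preserves each of the classes $\hh_i$ of Lemma \ref{lem:classes}. Let $\Psi_i:T\to L^2(\mu|_{\hh_i};\C)$ be a primitive of the restriction of $\omega$ to $\hh_i$. For $g\in G_0$, the difference $\Psi_i(gp)-g\Psi_i(p)$ does not depend on $p$. So $\Psi_i$ is equivariant for an affine isometric action of $G_0$. By the definition of $\hh_i$, its differential has rank at most one.

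On $\hh_i$, the function $F(p)-2\,\mathrm{Re}\,\Psi_i(p)$ does not depend on $p$. Since $\Psi_i$ is non-constant, there is $B\subseteq\hh_i$ of finite measure such that $p\mapsto\int_BF(p)\,d\mu$ is non-constant. This function is bounded, because $0\leq F\leq1$. Lemma \ref{lem:curve} then provides $\rho_i:G_0\to\PSL$ such that $F(gp)=F(p)$ on $\hh_i$ for all $g\in\ker\rho_i$.

Outside $\hh^*$, the function $F(p)$ does not depend on $p$. Hence $gF(p)=F(gp)=F(p)$ for all $g\in N$.
\end{proof}

To return to median spaces we use two results of Fioravanti. The \emph{Roller compactification} $\overline X$ of a complete median space $X$ of finite rank is defined in \cite{F2}. It contains $X$, and isometries extend to it.

\begin{thm}[Fioravanti]\label{thm:fio}
Let a finitely generated group $L$ act by isometries on a complete median space $X$ of finite rank $r$, and let $o\in X$.
\begin{enumerate}
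\item\label{fio1} \cite[Theorem A]{F4} The cocycle $g\mapsto 1_{\sigma_{go}}-1_{\sigma_o}$, with values in $L^2(\hh(X))$, is a pointwise limit of coboundaries if and only if $L$ has a finite orbit in $\overline X$.
\item\label{fio2} \cite[Theorem F]{F3} If $L$ fixes a point of $\overline X$, then a finite index subgroup of $L$ has a homomorphism to $\R^r$ such that every finitely generated subgroup of its kernel has a finite orbit in $X$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:qp}]
Apply Theorem \ref{thm:walls} to the structure $\mu$ that Example \ref{ex:median} puts on an orbit $Go$. The space $L^2(\mu)$ embeds equivariantly in $L^2(\hh(X))$, and this embedding identifies the two cocycles. The restriction of the cocycle to $N$ is thus a pointwise limit of coboundaries. Assertion (1) follows from Theorem \ref{thm:fio}\eqref{fio1}.

Let $L\leq N$ be free of rank two. By (1), a finite index subgroup of $L$ fixes a point of $\overline X$. The kernel of a homomorphism from a non-abelian free group to $\R^r$ contains a free group of rank two. By Theorem \ref{thm:fio}\eqref{fio2}, some such subgroup has a finite orbit in $X$. One of its finite index subgroups fixes a point of $X$, which proves (2).
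\end{proof}

\section{Braid groups and mapping class groups.}\label{sec:braids}

Let $G=\PMod(S_{0,5})$. It is the fundamental group of the smooth affine surface
$$\{(z,w)\in\C^2\mid z,w\notin\{0,1\},\ z\neq w\}.$$
We use the following standard facts, for which we refer to \cite{FM}.
\begin{itemize}
\item The pure braid group $P_4$ splits as $G\times\Z$, where $\Z$ is its centre. The subgroup $P_3\cong F_2\times\Z$ meets this centre trivially, so it embeds in $G$.
\item The Birman exact sequence gives a normal subgroup $K\cong F_3$ of $G$. By the Dehn--Nielsen--Baer theorem, the action of $G$ on $K$ by conjugation is faithful. In particular, $G$ has trivial centre.
\end{itemize}

\begin{lem}\label{lem:kernels}
Let $G_0$ be a finite index subgroup of $G$. For all homomorphisms $\rho_1,\dots,\rho_s:G_0\to\PSL$, the intersection of their kernels contains a non-abelian free group.
\end{lem}

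\begin{proof}
The centralizer of a non-trivial element of $\PSL$ is abelian, whereas $G_0$ contains a copy of $F_2\times\Z$. So each $N_i=\ker\rho_i$ is non-trivial.

Let $K_0=K\cap G_0$. Roots are unique in a free group, so an automorphism of $K$ that is the identity on $K_0$ is trivial. Hence $K_0$ has trivial centralizer in $G$. Two normal subgroups of $G_0$ with trivial intersection commute, so $N_i\cap K_0\neq1$ for every $i$.

A non-trivial normal subgroup of the non-abelian free group $K_0$ is itself a non-abelian free group. Two such subgroups cannot commute, so they intersect non-trivially. By induction, $K_0\cap N_1\cap\dots\cap N_s$ is a non-abelian free group.
\end{proof}

\begin{thm}\label{thm:five}
Let $\Gamma$ be a group containing a copy of a finite index subgroup of $\PMod(S_{0,5})$. In every isometric action of $\Gamma$ on a complete median space of finite rank, the stabilizer of some point contains a non-abelian free group.
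\end{thm}

\begin{proof}
By the Riemann existence theorem, finite index subgroups of $G$ are quasi-projective. Combine Theorem \ref{thm:qp}(2) with Lemma \ref{lem:kernels}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:special}]
For $n\geq4$ we have $G\leq P_4\leq B_n$, so Theorem \ref{thm:five} applies to every finite index subgroup $\Gamma$ of $B_n$. Applied to the vertex set of a finite dimensional CAT(0) cube complex, it rules out both proper and free actions.

The group $\Gamma$ is finitely generated. If it embedded in a right-angled Artin group or in a Coxeter group, it would embed in a finitely generated one. These groups act properly on finite dimensional CAT(0) cube complexes: the former on the universal cover of the Salvetti complex, and the latter by \cite{NibloReeves}. This is a contradiction.

Finally, $P_3\cong F_2\times\Z$ is a right-angled Artin group and contains $P_2$, so $B_n$ is virtually special for $n\leq3$.
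\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mcg}]
We check that each group contains a copy of $G$, and apply Theorem \ref{thm:five}. Since $G$ has trivial centre, any homomorphism with central kernel from a group containing $G$ is injective on $G$.

The quotient of $B_4$ by its centre is a subgroup of $\mathrm{Aut}(F_2)$, by \cite{DFG}. For $n\geq5$, the group $\PMod(S_{0,n})$ is the quotient of $P_{n-1}$ by its centre.

If $g\geq1$ and $3g-3+n\geq2$, then $S_{g,n}$ contains a torus $S'$ with two boundary components, neither of which bounds a disc. The Birman--Hilden theorem embeds $B_4$ in $\Mod(S')$. The kernel of $\Mod(S')\to\Mod(S_{g,n})$ lies in the group generated by the boundary twists \cite[Theorem 3.18]{FM}, so it is central.

In all these cases there is no proper action on a median space of finite rank. Indeed, the completion of such a space is again median of finite rank \cite{CDH,F2}, and an infinite group that fixes a point of the completion has bounded orbits. When $3g-3+n\leq1$, the group $\Mod(S_{g,n})$ is finitely generated and virtually free, so it acts properly on a tree.
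\end{proof}

\begin{rem}
Theorem \ref{thm:five} also applies to every Artin group whose Coxeter diagram has a subdiagram of type $A_3$, since such a group contains $B_4$ \cite{vdL}.
\end{rem}

\end{document}
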